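\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Global uniqueness for piecewise analytic and generic wave speeds from one point source in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The coefficient of the equation $c(x)u_{tt}=\Delta u$ in $\R^3$ is sought from the wave of one impulsive point source, recorded for a finite time $T$ in an arbitrarily small neighborhood of that source. These data determine every sufficiently smooth piecewise analytic coefficient, among all sufficiently smooth coefficients, wherever the travel time from the source is less than $T/2$. The same is true for a generic $C^\infty$ coefficient. No smallness, monotonicity or condition on geodesics is imposed, and the depth $T/2$ is optimal. Next, for data on a surrounding surface, Lipschitz stability and convergence of a method which needs no first guess are proved on an open dense set of coefficients with regular geodesics. The key step is an application of a Carleman estimate in complex time.
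\end{abstract}

\textbf{Key Words}: Coefficient inverse problem, single point source, backscattering data, Carleman estimate, generic uniqueness, Lipschitz stability.

\textbf{AMS subject classifications.} 35R30, 35L05.

\section{Introduction}

This paper is about the Coefficient Inverse Problem (CIP) of finding $c(x)$ in the equation $c(x)u_{tt}=\Delta u$, $x\in\R^3$, when the medium is initially at rest and is excited once, at one point. The wave is recorded for a finite time, possibly only near the source. We compare two media with the same data and examine the difference of their waves just behind the front. First, we show that if one of the waves is analytic in $t$ there, then the difference continues to complex $t$, although the second medium is not analytic. The equation is elliptic in the imaginary direction of time. Next, a Carleman estimate for this elliptic equation forces the two coefficients to agree. The main result is Theorem 2 (subsection 2.3), by which every piecewise analytic coefficient is determined among all sufficiently smooth ones. Corollary 1 gives the same conclusion for a generic $C^\infty$ coefficient.

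Our starting point is the work of Beilina and Klibanov \cite{BK}, who constructed a globally strongly convex functional for this equation. Following the method of Bukhgeim and Klibanov \cite{BuK}, they assumed that $\Delta u(x,0)>0$ throughout the unknown region and that $c$ is monotone along straight lines issuing from a point. They also pointed out, in subsection 2.4 of \cite{BK}, that the desirable case is that of a $\delta$-source with backscattering data, and that the method of \cite{BuK} does not cover such a source.

Linearized CIPs with impulsive sources were studied as early as \cite{LR}. As far as we know, the results on the nonlinear problem with one impulsive wave are the following. Romanov obtained local solvability and uniqueness within classes of coefficients analytic in the transverse variables \cite{R1,R2}. There both media are assumed to have this analyticity. Stability for $c$ close to a constant is proved in \cite{R2,MPS}. Oksanen, Rakesh and Salo \cite{ORS} showed that one plane wave, recorded on a surrounding sphere, distinguishes $c\equiv1$ from every other smooth coefficient. Stability estimates for one point source and regular geodesics were obtained in \cite{KR} and, together with a convexification method, in the recent work \cite{KLN}. In these two papers some derivatives are replaced by finite differences with a fixed step. For a potential, Stefanov \cite{S} proved generic results with data at all frequencies, and Rakesh and Salo \cite{RS} proved uniqueness from two opposite plane waves. In contrast, Theorem 2 concerns the principal part of the exact equation, uses one wave and local data, and allows large coefficients with caustics and trapped rays.

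We also consider data on a surrounding surface. For an open dense set of coefficients with regular geodesics we prove a Lipschitz stability estimate. We then deduce the convergence, for noisy data, of a method which minimizes a strongly convex functional at each step and needs no first guess. We do not prove uniqueness for \emph{every} smooth coefficient.

Several of the ideas below are borrowed. The last step in the proof of Theorem 1 is the argument of \cite{BuK}, with the wave front in place of the plane $\{t=0\}$, as in \cite{RS}. That argument needs a solution on both sides of the front. In \cite{RS} the second side comes from a second experiment, whereas here it comes from analytic continuation. The passage to an elliptic equation by a Gaussian convolution in time follows Robbiano \cite{Rob}. A reduction to an inverse elliptic problem was used for parabolic equations in \cite{IY}. Convergent progressing wave expansions go back to Hadamard, see also \cite{Lu}. The route from analytic to generic coefficients is modeled on Stefanov and Uhlmann \cite{SU}.

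Section 2 contains the statements. Theorem 1 is proved in section 3, and the wave near its front is described in section 4. Sections 5 and 6 contain the remaining proofs.

\section{The Coefficient Inverse Problem and Main Results}

Fix a bounded convex domain $\Omega\subset\R^3$ with $C^\infty$ boundary and put $S_T=\partial\Omega\times(0,T)$. For $j\le\infty$ let
\[
\M^j=\{c\in C^j(\R^3):\ c>0,\ c=1\text{ outside }\Omega\},
\]
with the $C^j$ topology. Throughout, $m\geq100$ is an absolute integer, large enough for the geometrical optics constructions of Lemmas 3, 5 and 7. Each of them uses a fixed finite number of derivatives, which we do not try to minimize. For $M>1$ the set
\[
\K_M=\{c\in\M^m:\ c\geq1/M,\ \|c-1\|_{H^{m+2}(\R^3)}\le M\}
\]
is convex and is compact in $\M^m$.

\textbf{Definition.} A coefficient $c\in\M^m$ is \emph{piecewise analytic} if there are closed sets $\Sigma_0\subset\Sigma\subset\overline\Omega$ such that:
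\begin{itemize}
\item $c$ is real analytic off $\Sigma$, and $\Sigma_0$ has two-dimensional Hausdorff measure zero;
\item near each point of $\Sigma\setminus\Sigma_0$ the set $\Sigma$ is a regular analytic surface, and the restriction of $c$ to either side of it extends analytically across it.
\end{itemize}
Piecewise polynomials of class $C^m$ on any finite polyhedral mesh are examples.

\textbf{Proposition 1.} \emph{Piecewise analytic coefficients are dense in $\M^j$ for every finite $j\geq m$, and also in every $\K_M$.}

\textbf{Proof.} Since $\Omega$ is convex, a dilation and a mollification approximate $c-1$ by a function of $C_0^\infty(\Omega)$. The latter is approximated in any given $C^j$ norm by tensor product splines of high degree supported in $\Omega$. In the case of $\K_M$, first multiply $c-1$ by $1-\eps$ and then approximate in $H^{m+2}$. $\square$

\subsection{Coefficient Inverse Problem}

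Let the source be located at $x_0\notin\overline\Omega$, and let $u$ solve
\begin{equation}
c(x)u_{tt}=\Delta u\ \text{ in }\R^3\times(0,\infty),\qquad u(x,0)=0,\quad u_t(x,0)=\delta(x-x_0).\label{eq:u}
\end{equation}
The function $u_t$ corresponds to the initial condition $u(x,0)=\delta(x-x_0)$ discussed in \cite{BK}. Extend $u$ by zero to $t<0$, and let $\partial_t^{-1}$ denote integration from $-\infty$. It is convenient to work with $U=\partial_t^{-2}u$, which carries the same information:
\[
P_cU=t_+\,\delta(x-x_0),\qquad U=0\text{ for }t<0,\qquad P_c=c(x)\partial_t^2-\Delta .
\]
For $c\equiv1$ the solution is $U_0=(t-|x-x_0|)_+/(4\pi|x-x_0|)$. In general, if $\chi(x)$ is a cutoff near $x_0$, then $P_c(U-\chi U_0)$ is locally in $L_2$. Hence $U-\chi U_0$ has finite energy, and $U$ depends continuously, as a distribution, on $(c,x_0)$.

Let $d_c$ be the distance in the metric $c(x)\,dx^2$, and let $\tau(x)=d_c(x_0,x)$ be the travel time. Geodesics are parametrized by arc length in this metric. Objects related to a second coefficient $\wt c$ carry a tilde.

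\textbf{Coefficient Inverse Problem (CIP).} Let $\omega\subset\R^3\setminus\overline\Omega$ be a nonempty open set and let $T>0$. Given $U$ on $\omega\times(0,T)$ for a single position $x_0$, find $c(x)$.

Let $\ell$ be the infimum of the lengths of paths in $\R^3\setminus\overline\Omega$ which join $x_0$ to $\omega$. In particular, $\ell=0$ if $x_0\in\omega$.

\subsection{Local uniqueness at a wave front}

Our basic tool concerns a linear problem. Let $O$ be a ball centered at a point $p$, and let $c,\tau\in C^2(\overline O)$ be any functions with $|\nabla\tau|^2=c>0$. For $\rho>\max|\tau-\tau(p)|$ put
\[
Q=\{(x,t):\ x\in O,\ \tau(x)<t<\tau(p)+\rho\}.
\]

\textbf{Theorem 1.} \emph{Let $R(x,t)$ be bounded and measurable on $O\times\{t\in\mathbb{C}:|t-\tau(p)|<\rho\}$ and holomorphic in $t$. Let $f\in L_2(O)$ and $W\in H^1(Q)$. Suppose that the trace $W_0(x)=W(x,\tau(x))$ belongs to $H^1(O)$ and that}
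\begin{equation}
P_cW=f(x)R(x,t)\ \text{ in }Q,\qquad |f|\le C(|W_0|+|\nabla W_0|)\ \text{ in }O.\label{eq:lin}
\end{equation}
\emph{Let $B$ be an open ball with $p\in\partial B$, whose outer normal $\nu$ at $p$ satisfies $\nu\cdot\nabla\tau(p)>0$. If $W=0$ for $x\in B$, then $f=0$ in a neighborhood of $p$.}

\textbf{Remark 1.} The function $W$ is given only on one side of the characteristic surface $\{t=\tau(x)\}$. It vanishes \emph{inside} the ball $B$, so that no pseudoconvexity is available.

\subsection{Global uniqueness}

\textbf{Theorem 2.} \emph{Let $c\in\M^m$ be piecewise analytic and let $\wt c\in\M^m$ be arbitrary. If $\wt U=U$ on $\omega\times(0,T)$, then}
\begin{equation}
\wt c(x)=c(x)\quad\text{whenever}\quad 2\tau(x)+\ell<T.\label{eq:main}
\end{equation}
\emph{In particular, $\wt c\equiv c$ if $T>\ell+2\max_{\overline\Omega}\tau$.}

\textbf{Corollary 1.} \emph{There is a set $\mathcal G\subset\M^\infty$, which is a countable intersection of open dense sets, with the following property. For all $c\in\mathcal G$, $\wt c\in\M^{m+2}$ and all $x_0,\omega,T$, the equality $\wt U=U$ on $\omega\times(0,T)$ implies (\ref{eq:main}).}

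\subsection{Discussion of Theorem 2}

Nothing but smoothness and positivity is required of $\wt c$ in $\Omega$, and the interfaces of $c$ need not be known. Thus Theorem 2 does not follow from analytic continuation of the coefficient. The freedom of $\wt c$ is also what allows us to pass to Corollary 1.

Let $\omega$ be a ball of small radius $\eps$ about $x_0$, which is the extreme case of backscattering data. Then $c$ is determined in $\{2\tau<T\}$. By the finite speed of propagation, a change of $c$ in $\{2\tau>T+\eps\}$ does not affect the data. Hence the depth $T/2$ cannot be improved.

The values of $U$ on $S_T$ determine $U$ outside $\Omega$ for $t<T$. Therefore the problem is not overdetermined, and Theorem 2 applies with $\ell=0$ to boundary data of the kind used in \cite{BK}. Since $\Omega$ may be arbitrarily large while $T$ is finite, the theorem also covers a medium which fills a half space.

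\subsection{Stability and global convergence}

Fix an open ball $D\supset\overline\Omega\cup\{x_0\}$. We say that $c$ has \emph{regular geodesics} if every geodesic segment in $\overline D$ is free of conjugate points and is the only shortest path between its ends. In other words, the metric is simple in $\overline D$, which is an open condition. Let $L_c$ be the diameter of $\overline D$ in this metric. Denote by $\mathcal S_T$ the open set of $c\in\M^m$ with regular geodesics and $2L_c<T$. To treat noisy data we use the smoothed record
\[
F(c)=\partial_t^{-3}U\big|_{S_T}\in H^1(S_T).
\]

\textbf{Theorem 3.} \emph{For every $M>1$ there is an open dense subset $\mathcal O\subset\mathcal S_T$, containing all piecewise analytic elements of $\mathcal S_T$, with the following property. For each $c\in\mathcal O$ there is a constant $C$ such that for all $\wt c\in\K_M$}
\begin{align}
\|c-\wt c\|_{L_2(\Omega)}&\le C\|U-\wt U\|_{H^1(S_T)},\label{eq:lip}\\
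\|c-\wt c\|_{H^2(\Omega)}&\le C\|F(c)-F(\wt c)\|_{H^1(S_T)}^{3/4}.\label{eq:hol}
\end{align}

The coefficient $\wt c$ need not be close to $c$ and need not have regular geodesics. The right side of (\ref{eq:lip}) is understood as $+\infty$ if the trace is not in $H^1(S_T)$.

We show in section 6 that $F$ is differentiable and that for some $A=A(M,\Omega,x_0,T)>0$
\begin{equation}
\|F(c_2)-F(c_1)-F'(c_1)(c_2-c_1)\|_{H^1(S_T)}\le A\|c_2-c_1\|^2_{H^2(\Omega)},\quad c_1,c_2\in\K_M.\label{eq:taylor}
\end{equation}
Given data $F^\delta$, take a finite $\eps$-net of $\K_M$ in the norm of $H^2(\Omega)$, and let $c_0$ be a point of the net with the smallest residual $\|F(c_0)-F^\delta\|_{H^1(S_T)}$. Let $c_{n+1}$ be the unique minimizer on $\K_M$ of the strongly convex functional
\[
J_n(c)=\|F(c_n)+F'(c_n)(c-c_n)-F^\delta\|_{H^1(S_T)}+A\|c-c_n\|^2_{H^2(\Omega)}.
\]
This is the modified Gauss--Newton scheme of \cite{N}, started from a net as in \cite{AS}.

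\textbf{Theorem 4.} \emph{Let $c^*\in\mathcal O\cap\K_M$. There are numbers $\delta_0,C>0$ such that, if $\|F^\delta-F(c^*)\|_{H^1(S_T)}\le\delta\le\delta_0$ and $\eps\le\delta_0$, then}
\[
\|c_n-c^*\|_{H^2(\Omega)}\le C(\delta+2^{-n})^{3/4},\qquad n=0,1,\dots
\]

\textbf{Remark 2.} The size $M$ is arbitrary, and one net serves for all small noise levels. However, $\delta_0$ and $C$ depend on $c^*$ and are not explicit. Unlike \cite{BK}, we do not obtain a single functional which is convex on the whole admissible set.

\section{Proof of Theorem 1}

Below $C$ denotes different positive constants. We need two known results. The first is the theorem of Tataru \cite{T} on unique continuation across noncharacteristic surfaces, iterated along a path in the standard way, see \cite{KKL}. It extends to distributions by mollification in $t$.

\textbf{Lemma 1.} \emph{Let $c\in C^2$ be positive and let $\gamma:[0,l]\to\R^3$ be a path parametrized by arc length in the metric $c\,dx^2$. Let $-\infty\le a<b$. Suppose that $P_cZ=0$ in a neighborhood of the set $\{(\gamma(s),t):0\le s\le l,\ a+s<t<b-s\}$ and that $Z=0$ near $\{\gamma(0)\}\times(a,b)$. Then $Z=0$ near that whole set.}

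The second is the elliptic Carleman estimate. Let $x_1$ be the midpoint between $p$ and the center of $B$. For $\eta\in\R$ put
\[
\Lambda=c(x)\partial_\eta^2+\Delta,\qquad \psi=|p-x_1|^2-|x-x_1|^2-\eta^2,\qquad\varphi=e^{\mu\psi}-1,
\]
and let $X_\eps=\{|x-p|<\eps,\ |\eta|<\eps\}$. We have $\varphi(p,0)=0$. A direct computation gives $\psi\le-|x-p|^2/2-\eta^2$ for $x\notin B$. Hence, with some $\beta=\beta(\eps,\mu)>0$,
\begin{equation}
\varphi\le0\ \text{ if }x\notin B,\qquad\varphi\le-\beta\ \text{ if }x\notin B\text{ and }(x,\eta)\notin X_{\eps/2}.\label{eq:phi}
\end{equation}

\textbf{Lemma 2.} \emph{There is $\mu>0$ such that for every small $\eps$, all large $\lambda$, and all $Z\in H^1(X_\eps)$ with $\Lambda Z\in L_2(X_\eps)$ and $Z=0$ for $x\in B$,}
\begin{equation}
\lambda\int_{X_{\eps/2}}(|Z|^2+|\nabla_{x,\eta}Z|^2)e^{2\lambda\varphi}\le C\int_{X_\eps}|\Lambda Z|^2e^{2\lambda\varphi}+Ce^{-2\lambda\beta}\|Z\|^2_{H^1(X_\eps)}.\label{eq:carl}
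\end{equation}

Indeed, $\nabla\psi\neq0$ near $(p,0)$. So for large $\mu$ the estimate holds without the last term for compactly supported $H^2$ functions \cite[Chapter 8]{H}. Apply it to $Z$ times a cutoff equal to one on $X_{\eps/2}$, and use (\ref{eq:phi}) for the commutator.

We now prove Theorem 1. After a shift of $t$, a dilation of $(x,t)$ and a shrinking of $O$, we may assume that $\tau(p)=0$, $\rho=16$ and $|\tau|<1$ in $O$.

\textbf{Step 1. Approximate solutions in complex time.} Choose $\chi\in C_0^\infty(2,6)$ with $\chi=1$ on $[3,5]$. Define
\[
k_\lambda(z)=\frac{\sin\lambda z}{\pi z}e^{-\lambda z^2},\qquad (G_\lambda Z)(x,t)=\int k_\lambda(s-t)\chi(s)Z(x,s)\,ds.
\]
The function $G_\lambda W$ is entire in $t$ with values in $H^1(O)$, and it vanishes for $x\in B$. We claim that there are $r\in(0,1)$ and $\kappa>0$ such that for complex $t$ with $|t-4|\le2r$
\begin{equation}
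\|G_\lambda W(\cdot,t)\|_{H^1(O)}\le Ce^{C\lambda},\qquad\|(P_cG_\lambda W-fR)(\cdot,t)\|_{L_2(O)}\le Ce^{-\kappa\lambda}.\label{eq:G}
\end{equation}
The first bound is clear. For the second, integration by parts gives
\[
P_cG_\lambda W=f\,G_\lambda R+c\int k_\lambda(s-t)(2\chi'W_s+\chi''W)\,ds .
\]
If $r$ is small, then $k_\lambda(s-t)$ is exponentially small for real $s$ with $|s-4|\geq1$. So it suffices to show that the following integral differs from $R(x,t)$ by an exponentially small amount:
\[
\int_3^5k_\lambda(s-t)R(x,s)\,ds=\frac1{2\pi i}\int_3^5\big(e^{\lambda(iz-z^2)}-e^{\lambda(-iz-z^2)}\big)R(x,s)\frac{ds}{z},\qquad z=s-t.
\]
Let $\Gamma_\pm$ be the broken line with vertices $3$, $4\pm i/2$, $5$. Move the contour to $\Gamma_-$. Then, for the first exponential only, move it to $\Gamma_+$. The residue at $s=t$ contributes $R(x,t)$. For $t=4$ and $s\in\Gamma_\pm$,
\[
\operatorname{Re}(\pm iz-z^2)=-|\operatorname{Im}z|+(\operatorname{Im}z)^2-(\operatorname{Re}z)^2<0 .
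\]
By compactness the left side stays below a negative constant for $|t-4|\le2r$, if $r$ is small. This proves (\ref{eq:G}).

We now extrapolate from $t=4$ back to the front. For $|t|\le r$ set
\[
W_n(x,t)=\sum_{j=0}^n\frac{(-4)^j}{j!}\,\partial_t^j(G_{A_1n}W)(x,t+4).
\]
This operation commutes with $P_c$. By the Cauchy inequalities, it increases the bounds (\ref{eq:G}) by a factor of at most $2(4/r)^n$. When applied to $R$, it gives $R+O(2^{-n})$, since $R$ is bounded and holomorphic in the disc of radius $11$ about $t+4$. Choosing the constant $A_1$ large, we obtain for $|t|\le r$ and $n\geq1$
\begin{equation}
\|W_n\|_{H^1(O)}\le Ce^{Cn},\qquad\|P_cW_n-fR\|_{L_2(O)}\le C2^{-n},\qquad W_n=0\text{ for }x\in B.\label{eq:Wn}
\end{equation}

\textbf{Step 2. Convergence near $p$.} Fix a small $\eps\le r/4$. For real $|\sigma|\le r/4$ put $Z_n(x,\eta)=(W_{n+1}-W_n)(x,\sigma+i\eta)$. On functions holomorphic in $t$ we have $\Lambda=-P_c$. Therefore
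\[
\|\Lambda Z_n\|_{L_2(X_\eps)}\le C2^{-n},\qquad\|Z_n\|_{H^1(X_\eps)}\le Ce^{Cn}.
\]
By (\ref{eq:phi}), $\varphi\le0$ on $\supp Z_n$. So if $\lambda=A_2n$ with a large constant $A_2$, the right side of (\ref{eq:carl}) is at most $C4^{-n}$. Take $\eps'<\eps/2$ such that $e^{2A_2\varphi}\geq1/2$ in $X_{\eps'}$. Then
\[
\|Z_n\|^2_{H^1(X_{\eps'})}\le C2^{-n},
\]
uniformly in $\sigma$. For holomorphic functions, convergence in $L_2$ implies locally uniform convergence. Hence there are $r'>0$ and a ball $O'$ about $p$ such that $W_n$ converges for $|t|<r'$ to a holomorphic function $W^\sharp$ with values in $H^1(O')$. By (\ref{eq:Wn}),
\[
P_cW^\sharp=fR,\qquad W^\sharp=0\text{ for }x\in B.
\]
We shrink $O'$ so that $|\tau|<r'/4$ in it.

\textbf{Step 3. $W^\sharp$ continues $W$.} The difference $W-W^\sharp$ solves the homogeneous equation in $\{x\in O',\ \tau(x)<t<r'\}$ and vanishes for $x\in B$. Integral curves of $\nabla\tau/c$ have unit speed in the metric $c\,dx^2$, and $\tau$ grows along them at unit rate. Since $\nu\cdot\nabla\tau(p)>0$, there is $l\in(0,r'/4)$ such that, for every $x$ near $p$, the integral curve of length $l$ ending at $x$ lies in $O'$ and starts in $B$. Lemma 1 with $a=\tau(x)-l$ and $b=r'$ gives $W=W^\sharp$ for $x$ near $p$ and $\tau(x)<t<r'/2$. Thus $W_0(x)=W^\sharp(x,\tau(x))$ near $p$, and (\ref{eq:lin}) implies
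\[
|f(x)|\le C|Y(x,\tau(x))|,\qquad Y=(W^\sharp,\nabla_xW^\sharp,W^\sharp_t).
\]

\textbf{Step 4. Conclusion.} Take a new, smaller $\eps$, and put $\varphi_0(x)=\varphi(x,0)$. In $X_\eps$,
\[
\varphi_0-C\eta^2\le\varphi\le\varphi_0-\eta^2/C .
\]
Since $Y$ is holomorphic in $t$, the value $|Y(x,\tau(x))|^2$ does not exceed the mean of $|Y(x,\cdot)|^2$ over the disc of radius $\lambda^{-1/2}$ about $\tau(x)$. On that disc $e^{2\lambda\varphi_0}\le Ce^{2\lambda\varphi}$. Using (\ref{eq:carl}) for each $\sigma$, we obtain
\begin{align*}
\int_{|x-p|<\eps/2}|f|^2e^{2\lambda\varphi_0}dx&\le C\lambda\int_{-r'/2}^{r'/2}\int_{X_{\eps/2}}|Y(x,\sigma+i\eta)|^2e^{2\lambda\varphi}\,dx\,d\eta\,d\sigma\\
&\le C\int_{X_\eps}|f|^2e^{2\lambda\varphi}\,dx\,d\eta+Ce^{-2\lambda\beta}\\
&\le\frac{C}{\sqrt\lambda}\int_{|x-p|<\eps/2}|f|^2e^{2\lambda\varphi_0}dx+Ce^{-2\lambda\beta}.
\end{align*}
In the last line we used (\ref{eq:phi}) and the fact that $f=0$ in $B$. For large $\lambda$ the first term on the right is absorbed. Letting $\lambda\to\infty$, we see that $f=0$ in the neighborhood of $p$ where $\varphi_0>-\beta$. $\square$

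\section{The Wave Near Its Front}

Call a point $x\ne x_0$ \emph{regular} if it is joined to $x_0$ by exactly one shortest geodesic $\gamma_x$ and is not conjugate to $x_0$ along it. We use the following standard facts about the cut locus. Regular points form an open set of full measure, which contains $\gamma_x\setminus\{x_0\}$ together with $x$. On this set $\tau$ and the initial direction $\theta\in S^2$ of $\gamma_x$ are coordinates of class $C^{m-1}$.

For piecewise analytic $c$, call a regular point $x$ \emph{good} if $\gamma_x$ misses $\Sigma_0$ and meets $\Sigma$ only transversally. Then $\gamma_x$ has finitely many crossings with $\Sigma$. At a crossing, the \emph{near side} of $\Sigma$ is the one from which $\gamma_x$ arrives, and the other is the \emph{far side}. Good points form an open set. This set has full measure, since the map $x\mapsto\theta$ takes the regular points of $\Sigma_0$ to a null set of $S^2$, and the critical values of its restriction to $\Sigma\setminus\Sigma_0$ form a null set by Sard's theorem.

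\textbf{Lemma 3.} \emph{Let $c\in\M^m$ and let $p$ be regular. Near $(p,\tau(p))$ there is a function $V\in C^{100}$ such that}
\begin{equation}
U=V\ \text{ for }t\geq\tau(x),\qquad V(x,\tau(x))=0,\qquad V_t(x,\tau(x))>0.\label{eq:V}
\end{equation}

\textbf{Proof.} On the set of regular points solve the transport equations
\begin{equation}
(2\nabla\tau\cdot\nabla+\Delta\tau)v_j=\Delta v_{j-1},\qquad v_0=0,\label{eq:tr}
\end{equation}
with $v_1=1/(4\pi|x-x_0|)$ and $v_j=0$, $j\geq2$, near $x_0$. Then $v_1>0$. For a large fixed $J$,
\begin{equation}
\Pi=\sum_{j=1}^Jv_j\frac{(t-\tau)_+^j}{j!}\quad\text{satisfies}\quad P_c\Pi=t_+\delta(x-x_0)-\Delta v_J\frac{(t-\tau)_+^J}{J!}.\label{eq:Pi}
\end{equation}
Let $\Gamma=\{(\gamma_p(s),s):0\le s\le\tau(p)\}$, and let $\chi(x,t)$ be a cutoff with small support, equal to one near $\Gamma$. Then $P_c(U-\chi\Pi)$ is the sum of a $C^{J-1}$ function and a term supported in $\{t\geq\tau(x)\}\setminus\Gamma$. Since the shortest geodesic is unique,
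\begin{equation}
\{(x,t):\ \tau(x)\le t\le\tau(p)-d_c(x,p)\}=\Gamma.\label{eq:diamond}
\end{equation}
By the finite speed of propagation, the second term has no influence near $\Gamma$. By energy estimates and the embedding theorem, $U-\Pi\in C^{100}$ near $(p,\tau(p))$, and $U-\Pi=0$ for $t\le\tau$. It remains to set
\begin{equation}
V=\sum_{j=1}^Jv_j\frac{(t-\tau)^j}{j!}+(U-\Pi).\qquad\square\label{eq:Vdef}
\end{equation}

\textbf{Lemma 4.} \emph{Let $c$ be piecewise analytic and let $p$ be good. If $p\notin\Sigma$, then (\ref{eq:V}) holds with a function $V$ which is analytic near $(p,\tau(p))$. If $p\in\Sigma$, then such a function satisfies (\ref{eq:V}) for $x$ on the closed far side.}

\textbf{Proof.} By an \emph{analytic wave} we mean a series (\ref{eq:Pi}) with $J=\infty$ whose phase and amplitudes solve the eikonal and transport equations, are holomorphic in a common complex neighborhood, and satisfy $|v_j|\le C^jj!$ there. It converges for small $t-\tau$ and solves the wave equation.

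If $p\in\Sigma$, prolong $\gamma_p$ slightly. The crossings cut $\gamma_p$ into finitely many arcs. Near the first arc $c=1$ by analyticity, and $U_0$ is an analytic wave away from $x_0$. Suppose that an analytic wave $(\tau^I,v_j^I)$ is given near a crossing $z$, for the coefficient continued from the near side. We construct a transmitted wave along the closure of the next arc, and a reflected wave near $z$.

Let $n$ be the unit normal to $\Sigma$ pointing to the far side, and let $a=\partial_n\tau^I>0$. Define the phases by the eikonal equations of the respective sides and the conditions
\[
\tau^T=\tau^R=\tau^I,\qquad\partial_n\tau^T=a,\qquad\partial_n\tau^R=-a\quad\text{on }\Sigma.
\]
These are consistent because $c$ is continuous. For each phase introduce ray coordinates $(s,y)$. Here $y\in\R^2$ is an analytic coordinate on $\Sigma$ centered at $z$, and $s$ is proportional to arc length from $\Sigma$. The segment $y=0$, $0\le s\le1$ is the next arc for the transmitted wave and a short arc for the reflected one. For the former we continue $c$ analytically past both ends of the arc. Transversality and the absence of conjugate points show that these are analytic coordinates.

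We impose (\ref{eq:tr}) on both waves. Continuity across $\Sigma$ of the total field and of its normal derivative is equivalent to
\[
v_j^T=v_j^I+v_j^R,\qquad 2a\,v_j^R=\partial_n(v^T_{j-1}-v^R_{j-1}-v^I_{j-1})\quad\text{on }\Sigma .
\]
Divide $v_j^T$ and $v_j^R$ by nonvanishing solutions of their homogeneous transport equations, and call the resulting pair $b_j(s,y)$. The equations become
\[
b_j=\mathcal Tb_{j-1}+g_j,\quad b_0=0,\qquad(\mathcal Tb)(s,y)=(D_1b)(0,y)+\int_0^s(D_2b)(s',y)\,ds'.
\]
Here $D_1,D_2$ are matrix differential operators of orders $1$ and $2$. For some small $d$, their coefficients and the functions $g_j$ are holomorphic and bounded in $E_{2d}$, with $|g_j|\le C^jj!$, where
\[
E_d=\{(s,y)\in\mathbb{C}^3:\ \dist(s,[0,1])<d,\ |y_1|<d,\ |y_2|<d\}.
\]
We claim that if $|g|\le1$ in $E_{2d}$, $0<h\le d$ and $jh\le d$, then
\begin{equation}
|\mathcal T^jg|\le\Big(\frac C{h^2}\Big)^j\frac{(|s|+jh)^j}{j!}\quad\text{in }E_{2d-jh}.\label{eq:nagumo}
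\end{equation}
This follows by induction from the Cauchy inequalities on polydiscs of radius $h$. Indeed, the two terms of $\mathcal T$ produce the quantities
\[
\frac1h\,\frac{((j+1)h)^j}{j!}\qquad\text{and}\qquad\frac1{h^2}\int_0^{|s|}\frac{(s'+(j+1)h)^j}{j!}\,ds',
\]
and each is at most $h^{-2}(|s|+(j+1)h)^{j+1}/(j+1)!$. Taking $h=d/j$ in (\ref{eq:nagumo}), we get $|\mathcal T^jg|\le C^jj!$ in $E_d$. Since $b_j=\sum_{i=1}^j\mathcal T^{j-i}g_i$ and $i!(j-i)!\le j!$, it follows that $|b_j|\le C^jj!$. Thus both new waves are analytic.

Repeat this construction at every crossing. On the near side $\tau^R>\tau^I$, so each reflected wave vanishes near the points of $\Gamma$ which precede its crossing. Hence the waves patch together to an exact solution $\Pi$ of $P_c\Pi=t_+\delta(x-x_0)$ in a thin neighborhood of $\Gamma$, supported in $\{t\geq\tau\}$. By (\ref{eq:diamond}), as in Lemma 3, $U=\Pi$ near $\Gamma$. The wave of the last arc, with $(t-\tau)_+$ replaced by $t-\tau$, is the required $V$. $\square$

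The next lemma expresses the propagation of singularities. We include the proof because $c$ has only finite smoothness.

\textbf{Lemma 5.} \emph{Let $c\in\M^m$, let $\gamma$ be any geodesic with $\gamma(0)=x_0$, and let $t_*>0$. Then $U$ is not of class $C^3$ in any neighborhood of $(\gamma(t_*),t_*)$.}

\textbf{Proof.} Suppose the contrary. The Gaussian beam construction \cite{Ra}, carried to a fixed finite order, gives functions $b_\lambda\in C^4$ on $\R^3\times[-1,t_*+1]$, supported in any prescribed tube about the curve $(\gamma(t),t)$, such that
\[
b_\lambda(x_0,0)=1,\qquad\|b_\lambda\|_{L_1}\to0,\qquad\|P_cb_\lambda\|_{C^2}\to0\quad\text{as }\lambda\to\infty.
\]
Let $\chi\in C_0^\infty(-1,t_*+\eps)$ equal one on $[-1/2,t_*]$. Since $P_cU_{tt}=\delta(t)\delta(x-x_0)$,
\[
1=\int U\,\partial_t^2(\chi P_cb_\lambda)\,dx\,dt+\int U\,\partial_t^2\big([P_c,\chi]b_\lambda\big)\,dx\,dt .
\]
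The first integral tends to zero. If $\eps$ and the tube are small, then the second integrand is supported where $U\in C^3$. After three integrations by parts it also tends to zero, which is a contradiction. $\square$

\section{Proofs of Theorem 2 and Corollary 1}

We first locate a point at which Theorem 1 can be applied.

\textbf{Lemma 6.} \emph{Let $c$ be piecewise analytic. Let $f\in L_2(\R^3)$ be supported in $\overline\Omega$, and suppose that $f$ does not vanish almost everywhere in $\{\tau<r_0\}$. Let $N$ be the open set of regular points $x$ such that $\gamma_x$ misses $\supp f$. Then there are a good point $p\in\supp f$ with $\tau(p)<r_0$ and a ball $B\subset N$ with $p\in\partial B$ and $\nu\cdot\nabla\tau(p)>0$. If $p\in\Sigma$, then all points of the near side close to $p$ belong to $N$.}

\textbf{Proof.} Good points have full measure and $\Sigma$ has measure zero. So $\supp f$ contains a good point $q\notin\Sigma$ with $\tau(q)<r_0$. Choose one for which the number $k$ of crossings of $\gamma_q$ is least. For small $\eps$, the tube
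\[
\Theta=\{0<\tau<\tau(q)+\eps,\ |\theta-\theta(q)|<\eps\}
\]
consists of good points with $\tau<r_0$, and each of its geodesics has exactly $k$ crossings. By minimality, if $k\geq1$, then $f=0$ in the part of $\Theta$ before the last crossing.

Let $\Psi=\tau+A_3|\theta-\theta(q)|^2$, where $A_3\eps^2>\tau(q)$. Since $x_0\notin\supp f$, the function $\Psi$ attains its minimum over $\Theta\cap\supp f$ at some point $p$. The set $\{\Psi<\Psi(p)\}$ lies in $N$, and $\nabla\Psi\cdot\nabla\tau=c>0$. If $p\notin\Sigma$, take for $B$ a small ball in this set touching its boundary at $p$. If $p\in\Sigma$, then $p$ is a last crossing. In this case take a small ball tangent to $\Sigma$ at $p$ from the near side. $\square$

\textbf{Proof of Theorem 2.} Let $f=c-\wt c$ and $r_0=(T-\ell)/2$. Suppose that (\ref{eq:main}) fails, and take $N,p,B$ from Lemma 6, with $B$ so small that $\tau<r_0$ in it. The geodesic $\gamma_p$ arrives at $p$ through $B$, so $\gamma_p\setminus\{x_0,p\}\subset N$.

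\emph{Step 1. The waves agree over $N$.} Off $\supp f$ we have $P_c(\wt U-U)=0$. Apply Lemma 1 with $a=-\infty$ and $b=T$ to a path which goes from $\omega$ to $x_0$ outside $\overline\Omega$ and then follows $\gamma_x$. We obtain
\begin{equation}
\wt U(x,t)=U(x,t)\quad\text{for }x\in N,\ t<T-\ell-\tau(x).\label{eq:agree}
\end{equation}
If $\tau(x)<r_0$, this time interval extends beyond $\tau(x)$. For $x\in N$ the path $\gamma_x$ has the same length in both metrics, so $\wt\tau(x)\le\tau(x)$. If the inequality were strict and $\tau(x)<r_0$, then $\wt U=U=0$ near $(x,\wt\tau(x))$, contrary to Lemma 5. Hence
\begin{equation}
\wt\tau=\tau\quad\text{on }\overline N\cap\{\tau<r_0\}.\label{eq:times}
\end{equation}

\emph{Step 2. The point $p$ is regular for $\wt c$.} Let $\gamma$ be a shortest geodesic of $\wt c$ from $x_0$ to $p$, and let $\xi=\wt c\,\dot\gamma$ at $p$. Since $f(p)=0$, we have $|\xi|=|\nabla\tau(p)|$. The first variation formula gives
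\[
\wt\tau(p+v)\le\wt\tau(p)+\xi\cdot v+o(|v|).
\]
By (\ref{eq:times}) in $B$, this implies $(\xi-\nabla\tau(p))\cdot v\geq0$ whenever $\nu\cdot v<0$. So $\xi-\nabla\tau(p)$ is parallel to $\nu$. Therefore $\xi$ is either $\nabla\tau(p)$ or its mirror image in the tangent plane of $B$.

In the second case the prolongation of $\gamma$ enters $B$. Moreover, $\frac d{dt}\tau(\gamma(t))=\nabla\tau\cdot\xi/c<1$ at $p$. So for $t_*$ slightly greater than $\tau(p)$, the point $(\gamma(t_*),t_*)$ lies over $B$ and strictly behind the front. By Lemma 3 and (\ref{eq:agree}), $\wt U\in C^3$ near it. This contradicts Lemma 5.

Thus $\xi=\nabla\tau(p)$. The coefficients $c$ and $\wt c$ agree along $\gamma_p$ together with their derivatives. Hence $\gamma=\gamma_p$, and the Jacobi equations of the two metrics along it coincide. So $p$ is regular for $\wt c$, and $\nabla\wt\tau(p)=\nabla\tau(p)$.

\emph{Step 3. Reduction to Theorem 1.} Let $V$ be the analytic function of Lemma 4. Near $(p,\tau(p))$ define
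\[
W=\wt U-V\quad\text{for }t>\wt\tau(x).
\]
If $p\in\Sigma$, use this formula on the far side and put $W=0$ on the near side. For the relevant $x$, the equation $P_cV=0$ holds for $t>\tau(x)$, and so for all $t$ near $\tau(p)$ by analyticity. Hence
\[
P_{\wt c}W=f\,V_{tt}\quad\text{for }t>\wt\tau(x).
\]
If $p\in\Sigma$, this equation also holds across $\Sigma$. Indeed, $f=0$ on the near side, and by (\ref{eq:agree}) and (\ref{eq:times}), $W=\wt U-U$ in a neighborhood of each point with $x\in\Sigma$, $t>\wt\tau(x)$.

By Lemma 3 for $\wt c$, the function $W$ is Lipschitz and $\wt U$ vanishes on its front. So the trace of $W$ there is
\[
W_0=\alpha\,(\tau-\wt\tau),\qquad\alpha(x)=\int_0^1V_t\big(x,\tau+s(\wt\tau-\tau)\big)\,ds .
\]
On the near side both members of this formula vanish. Near $p$ the function $\alpha$ is positive and of class $C^1$. The eikonal equations give
\[
f=\nabla(\tau+\wt\tau)\cdot\nabla(W_0/\alpha),
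\]
so that $|f|\le C(|W_0|+|\nabla W_0|)$. Finally, $W=0$ for $x\in B$ by (\ref{eq:agree}) and (\ref{eq:times}). Theorem 1, applied to $\wt c$ and $\wt\tau$, shows that $f=0$ near $p$. This contradicts $p\in\supp f$. $\square$

\textbf{Proof of Corollary 1.} Let $j\geq2$ be an integer and let $T'>0$ be rational. Let $\mathcal B_{j,T'}$ be the set of $c\in\M^m$ for which there exist $\wt c\in\K_j$, a source with $2/j\le\dist(x_0,\Omega)\le j$, and a point $q\in\overline\Omega$ such that
\[
\wt U=U\text{ on }\{|x-x_0|<1/j\}\times(0,T'),\qquad2\tau(q)\le T'-1/j,\qquad|c(q)-\wt c(q)|\geq1/j .
\]
The triple $(\wt c,x_0,q)$ ranges over a compact set, and these conditions survive limits. Hence $\mathcal B_{j,T'}$ is closed in $\M^m$. By Theorem 2 it contains no piecewise analytic coefficient. By Proposition 1 its complement is open and dense in $\M^k$ for every finite $k\geq m$. Since $\M^\infty$ is dense in each $\M^k$, the set $\M^\infty\setminus\mathcal B_{j,T'}$ is open and dense in $\M^\infty$. Let $\mathcal G$ be the intersection of these sets.

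Suppose that $c\in\mathcal G$, the data agree, and (\ref{eq:main}) fails at a point $q$. Choose a rational $T'$ with $2\tau(q)<T'<T-\ell$. By Lemma 1, $\wt U=U$ near $\{x_0\}\times[0,T']$. Hence $c\in\mathcal B_{j,T'}$ for large $j$, which is impossible. $\square$

\section{Proofs of Theorems 3 and 4}

Let $D'$ be a ball concentric with $D$, slightly smaller, and still containing $\overline\Omega\cup\{x_0\}$. Fix a smooth domain $\Omega_1$ with $\overline\Omega\subset\Omega_1$ and $\overline\Omega_1\subset D'\setminus\{x_0\}$.

\textbf{Lemma 7.} \emph{For $c\in\mathcal S_T$ the function (\ref{eq:Vdef}) belongs to $C^{100}(\overline\Omega_1\times[0,T])$, with a bound which is locally uniform in $c$. It satisfies (\ref{eq:V}) there and depends continuously on $c$ in the $C^{99}$ norm.}

\textbf{Proof.} The function $\Pi$ of (\ref{eq:Pi}) is now defined over all of $D$. Take $\chi_1\in C_0^\infty(D)$ equal to one near $\overline{D'}$. Let $E$ be the retarded solution of $E_{tt}-\Delta E=[\Delta,\chi_1]\Pi$. It is a finite sum of integrals
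\[
\int\frac{g_j(z)}{|x-z|}\big(t-\tau(z)-|x-z|\big)_+^j\,dz,\qquad j\geq0,\quad\supp g_j\subset\supp\nabla\chi_1 .
\]
For $x\in\overline{D'}$ the $z$-gradient of $\tau(z)+|x-z|$ does not vanish. Otherwise a geodesic would leave the convex set $\overline{D'}$ and return to it, although $c=1$ outside. Integration by parts in $z$ shows that $E$ has any prescribed finite smoothness over $\overline{D'}$, provided that $m$ is large. Next,
\[
P_c(U-\chi_1\Pi-E)=\chi_1\Delta v_J\frac{(t-\tau)_+^J}{J!}-(c-1)E_{tt}.
\]
Energy estimates give $U-\Pi\in C^{100}$ over $\overline\Omega_1$. All bounds are locally uniform in $c$. Continuity follows from these bounds and the continuity of $\tau$, $v_j$ and $U$ with respect to $c$. $\square$

For $c_1,c_2\in\mathcal S_T$, with corresponding functions $\tau_i,U_i,V_i$, put
\[
\mathfrak d=\|V_1-V_2\|_{H^1(\{x\in\Omega_1\setminus\overline\Omega,\ \tau_1(x)<t<T\})}.
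\]

\textbf{Lemma 8.} \emph{Every piecewise analytic $c\in\mathcal S_T$ has an open neighborhood $\mathcal N\subset\mathcal S_T$ such that $\|c_1-c_2\|_{L_2(\Omega)}\le C\mathfrak d$ for all $c_1,c_2\in\mathcal N$.}

\textbf{Proof.} Otherwise there are sequences $c_1,c_2\to c$, whose index we omit, with $c_1\ne c_2$ and $\mathfrak d/\|c_1-c_2\|_{L_2}\to0$. Take $\chi\in C_0^\infty(\Omega_1)$ equal to one near $\overline\Omega$, and define
\[
\eps=\|\chi(\tau_2-\tau_1)\|_{H^1},\qquad\zeta=\frac{\chi(\tau_2-\tau_1)}{\eps},\qquad f=\frac{c_2-c_1}{\eps},\qquad W=\frac{\chi(V_1-V_2)}{\eps}.
\]
We consider $W$ in $Q=\{\tau_1<t<T\}$. In $\Omega$ we have $f=\nabla(\tau_1+\tau_2)\cdot\nabla\zeta$, and $f=0$ elsewhere. So $f$ is bounded in $L_2$ and $\mathfrak d/\eps\to0$. As in section 5, the trace of $W$ on $\{t=\tau_1\}$ is $W_0=\alpha\zeta$, where now $\alpha\to v_1>0$ in $C^1$. Since $\|\zeta\|_{H^1}=1$,
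\begin{equation}
1/C\le\|W_0\|_{H^1}\le C.\label{eq:norm}
\end{equation}
Further,
\[
P_{c_1}W=f\,\partial_t^2V_2+g\ \text{ in }Q,\qquad\eps g=-\chi P_{c_2}V_2-[\Delta,\chi](V_1-V_2).
\]
Since $|P_{c_2}V_2|\le C(\tau_2-t)_+$, we have
\[
\eps^2\|g\|^2_{L_2(Q)}\le C\int\chi^2|\tau_1-\tau_2|^3dx+C\mathfrak d^2=o(\eps^2).
\]
The surface $\{t=\tau_1\}$ is characteristic, so the energy identity reads
\begin{equation}
\int_{\tau_1<t}\big(c_1W_t^2+|\nabla W|^2\big)(x,t)\,dx=\int_{\tau_1<t}|\nabla W_0|^2dx+2\iint_{\tau_1<s<t}(f\,\partial_s^2V_2+g)W_s\,dx\,ds.\label{eq:energy}
\end{equation}
By the Gronwall inequality, $W$ is bounded in $H^1(Q)$. Extend $W$ by $W_0(x)$ for $0<t<\tau_1$. Along a subsequence, $W$, $\zeta$, $f$ converge weakly in $H^1$, $H^1$, $L_2$ to some $W^*,\zeta^*,f^*$.

\emph{The weak limits vanish.} We have $P_cW^*=f^*V_{tt}$ for $\tau<t<T$. In this region $W^*=0$ for $x\notin\overline\Omega$, because $\mathfrak d/\eps\to0$. The trace of $W^*$ on the front is $v_1\zeta^*$, and $f^*=2\nabla\tau\cdot\nabla\zeta^*$ in $\Omega$. Thus the inequality in (\ref{eq:lin}) holds. Define $N$ as in Lemma 6 for $f^*$. Lemma 1, applied along $\gamma_x$, gives
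\[
W^*(x,t)=0\quad\text{for }x\in N,\ \tau(x)<t<T-\tau(x).
\]
Note that $\tau<L_c<T/2$ on $\overline\Omega_1$. If $f^*\neq0$, Lemma 6 provides a point $p\in\supp f^*$ and a ball $B$. Near $(p,\tau(p))$ we may replace $V$ in the product $f^*V_{tt}$ by the analytic function of Lemma 4. Theorem 1 then gives $f^*=0$ near $p$, a contradiction. Hence $f^*=0$ and $W^*=0$ for $\tau<t<T-\tau$. In particular, $W^*$ vanishes near $t=L_c$, and so at all later times. Therefore $W^*=0$ and $\zeta^*=0$. By compactness of embeddings, $W$, $W_0$ and the trace of $W$ at any fixed time tend to zero in $L_2$.

\emph{The late energy tends to zero.} Let $Y$ solve $P_{c_1}Y=f\,\partial_t^2V_2$ for $L_c<t<T$, with zero Cauchy data at $t=L_c$. Energy estimates for $Y$ and $Y_t$, together with the equation, bound $Y$ in $H^2$. Its support is bounded and $f\rightharpoonup0$, so $Y\to0$ in $H^1$.

Consequently $Z=W-Y$ tends to zero weakly in $H^1$, and strongly for $x\notin\Omega_1$. Also $P_{c_1}Z=g\to0$ in $L_2$. The microlocal defect measure of $\nabla_{x,t}Z$ is then carried by the characteristic set of $P_c$ and is invariant under its bicharacteristic flow \cite{G,BDL}. The difference between $c_1$ and $c$ does not affect this, since the commutator of $c_1-c$ with a fixed first order pseudodifferential operator tends to zero in operator norm. Every geodesic of length $T-L_c>L_c$ leaves $\overline D$, so the measure vanishes. Hence, along a subsequence, the left side of (\ref{eq:energy}) tends to zero for some fixed $t\in(L_c,T)$.

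For this $t$, integration by parts in $s$ gives
\[
\iint_{\tau_1<s<t}f\,\partial_s^2V_2\,W_s=\int\big[f\,\partial_s^2V_2\,W\big]_{s=\tau_1}^{s=t}\,dx-\iint_{\tau_1<s<t}f\,\partial_s^3V_2\,W\to0 .
\]
Now (\ref{eq:energy}) yields $\nabla W_0\to0$ in $L_2$. This contradicts (\ref{eq:norm}). $\square$

\textbf{Proof of (\ref{eq:taylor}).} Let $G^c=\partial_t^{-3}U$. Near $\overline\Omega$ its first four time derivatives are in $L_2$. For $h=c_2-c_1$, let $G'$ be the retarded solution of $P_{c_1}G'=-hG^{c_1}_{tt}$, and put $F'(c_1)h=G'|_{S_T}$. Then
\[
P_{c_2}(G^{c_2}-G^{c_1}-G')=-hG'_{tt}.
\]
The energy estimate gains one time derivative. Hence $\|\partial_t^3G'\|_{L_2}\le C\|h\|_{L_\infty}$, and the last right side, together with its time derivative, is $O(\|h\|^2_{L_\infty})$ in $L_2$. The energy estimate and the equation bound $G^{c_2}-G^{c_1}-G'$ in $H^2$ by $C\|h\|^2_{L_\infty}$. The trace and embedding theorems give (\ref{eq:taylor}). The same estimates show that $F(c)\in H^1(S_T)$, that $F'(c)$ is bounded, and that $F$ is locally Lipschitz on $\M^m$ with respect to the $L_\infty$ norm. $\square$

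\textbf{Proof of Theorem 3.} Let $c$ and $\mathcal N$ be as in Lemma 8, with $\mathcal N$ small. Let $c_1,c_2\in\mathcal N$ and $Z=U_1-U_2$. Outside $\Omega$ the function $Z$ solves the free wave equation with zero initial data. The regularity theorem for the Dirichlet problem \cite{LLT} gives
\begin{equation}
\|Z\|_{H^1((\R^3\setminus\overline\Omega)\times(0,T))}\le C\|Z\|_{H^1(S_T)},\label{eq:ext}
\end{equation}
and the same holds for $\partial_t^{-3}Z$. For $t>\max(\tau_1,\tau_2)$ we have $V_1-V_2=Z$. For $\tau_1<t<\tau_2$ we have $Z_t=\partial_tV_1\geq1/C$, while $V_1-V_2$ is bounded in $C^1$. Hence $\mathfrak d\le C\|Z\|_{H^1(S_T)}$, and Lemma 8 gives (\ref{eq:lip}) for the pair $c_1,c_2$.

Next, for $x\in\Omega_1\setminus\overline\Omega$ put $e(x)=\|\partial_t^{-3}Z(x,\cdot)\|_{L_2(0,T)}$. On the interval $[\max(\tau_1,\tau_2),T]$ the function $\partial_t^{-3}Z(x,\cdot)$ is bounded in $C^{100}$. Interpolation for its $H^4$ norm gives $|V_1-V_2|\le Ce(x)^{0.96}$ there. At the left end of the interval one of the $V_i$ vanishes and the other is at least $|\tau_1-\tau_2|/C$. So $|\tau_1-\tau_2|\le Ce(x)^{0.96}$, and the bound for $V_1-V_2$ extends to $[\tau_1,T]$. Integrate in $x$, use (\ref{eq:ext}), and interpolate between $L_2$ and $H^{100}$ in $(x,t)$. The result is
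\[
\mathfrak d\le C\|F(c_1)-F(c_2)\|_{H^1(S_T)}^{0.96\cdot0.99}.
\]
Also $\|c_1-c_2\|_{H^2}\le C\|c_1-c_2\|_{L_2}^{0.98}$. Since $0.96\cdot0.99\cdot0.98>3/4$, Lemma 8 gives (\ref{eq:hol}) for the pair $c_1,c_2$.

It remains to treat distant coefficients. By (\ref{eq:ext}) and Theorem 2, $F(\wt c)\neq F(c)$ for $\wt c$ in the compact set $\K_M\setminus\mathcal N$. So $c$ has an open neighborhood $\mathcal N'\subset\mathcal N$ such that $\|F(c_1)-F(\wt c)\|_{H^1(S_T)}\geq1/C$ for $c_1\in\mathcal N'$ and $\wt c\in\K_M\setminus\mathcal N$. For these pairs the right sides of (\ref{eq:lip}) and (\ref{eq:hol}) are bounded below and the left sides are bounded above. Thus both estimates hold for all $c_1\in\mathcal N'$ and $\wt c\in\K_M$. Let $\mathcal O$ be the union of the sets $\mathcal N'$ over all piecewise analytic $c\in\mathcal S_T$. It is dense by Proposition 1. $\square$

\textbf{Proof of Theorem 4.} Applying (\ref{eq:taylor}) twice, we obtain
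\[
\|F(c_{n+1})-F^\delta\|_{H^1(S_T)}\le J_n(c_{n+1})\le J_n(c^*)\le\delta+2A\|c_n-c^*\|^2_{H^2(\Omega)}.
\]
Let $e_n=\|F(c_n)-F(c^*)\|_{H^1(S_T)}$. By (\ref{eq:hol}), $e_{n+1}\le2\delta+C_1e_n^{3/2}$ with some constant $C_1$. The choice of $c_0$ gives $e_0\le2\delta+C\eps$. Take $\delta_0$ so small that $C_1(e_0+4\delta)^{1/2}\le1/2$. Then, by induction, $e_n\le4\delta+2^{-n}e_0$. One more application of (\ref{eq:hol}) completes the proof. $\square$

\end{document}
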